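# Cluster formation in two dimensions: renormalization without duality and without the mean-field limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spatial population models with migration and neutral resampling have been sorted into universality classes on the hierarchical group of order $N$ in the limit $N\to\infty$, which serves as a proxy for $\mathbb Z^2$. We prove that this classification holds on $\mathbb Z^2$ itself, and on the hierarchical group for every fixed $N$. The state of a colony lies in a compact convex set, and resampling is a martingale noise acting in single colonies. It need not have a dual or be Markov.

We show that on large scales the volatility of the block averages equals the empirical covariance of the colonies. From this we deduce that on $\mathbb Z^2$ the average at time $t$ over a ball of radius $t^{\alpha/2}$ converges to a universal diffusion at time $\log(1/\alpha)$, in four classes: multi-type models with state-dependent resampling, isotropic models, models with correlated loci, and catalytic models. In each class the limiting diffusion matrix solves the renormalization fixed point equation. For the first two classes the result is quenched, with both migration and resampling in random environment.

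## 1 Introduction

### 1.1 Motivation and goal

A neutral population on $\mathbb Z^2$ forms mono-type clusters on many scales at once. Cox and Griffeath [CG86] proved that in the voter model the density of a type in a block of radius $t^{\alpha/2}$ at time $t$ converges to a Wright-Fisher diffusion at time $\log(1/\alpha)$. This behaviour is called *diffusive clustering*, and it is expected to be universal.

Dawson and Greven [DG93] proposed to explain this universality by renormalization. One replaces $\mathbb Z^2$ by the hierarchical group $\Omega_N$ and lets $N\to\infty$. The scales then separate, and the diffusion matrices on successive scales are linked by a non-linear transformation. Its orbit has been analyzed for three classes of compact state spaces:

1. Wright-Fisher and Fleming-Viot models (Baillon, Clément, Greven and den Hollander [BCGH95], Dawson, Greven and Vaillancourt [DGV95]).
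2. Isotropic models (den Hollander and Swart [HS98]).
3. Catalytic models (Fleischmann and Swart [FS06]).

In the critical regime the rescaled orbit converges to a solution of the *fixed point equation*
$$\tfrac12\sum_{i,j}w^*_{ij}\,\partial_i\partial_j w^*+w^*=0. \tag{1.1}$$
Cannings resampling was added in [GHKK14]. Greven, den Hollander and Klimovsky [GHK18] placed it in a random environment and classified the cluster formation, again as $N\to\infty$.

Much less is known without that limit. To our knowledge, the existing results on diffusive clustering of bounded populations rest on a dual coalescent, or on comparison of a one-dimensional model with one that has such a dual. See [CG86, CGS98, GLW07] for $\mathbb Z^2$ and [FG94, K96, CFG96] for $\Omega_N$. Swart [S00] found the limit law of a single colony in the isotropic class, but not the cluster sizes. Greven, Klenke and Wakolbinger [GKW01] used duality to treat a Wright-Fisher reactant with a voter catalyst. For a recent account of the hierarchical theory and its relation to the Euclidean one, see [GH26].

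The *goal* of this paper is three-fold:

1. Prove a renormalization identity that holds in a fixed geography and for every local resampling mechanism.
2. Derive from it the universal cluster formation on $\mathbb Z^2$.
3. Determine the effect of a quenched random environment.

### 1.2 Summary of the main results

Let $G(t)$ be the Green function of the migration truncated at time $t$. We measure scales by $\tau=\log[G(t)/G(T)]$, where $T$ is the time needed to cross a block. Our first theorem says that the volatility of the block averages, as a process in $\tau$, equals the empirical covariance of the colonies in the block.

The reason is that the same noise produces both quantities. It enters the variance of a single colony with weight $G(T)$, and the variance of the block average with weight $\mathrm dG(T)$. Its intensity is unknown, but it cancels from the ratio. Therefore no local equilibrium has to be identified.

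In the Fleming-Viot and isotropic classes the empirical covariance is a function of the block average, and the limit follows. For correlated loci and for catalytic models we bound the covariance by two envelopes and prove that these coincide. Correlations between loci turn out to vanish on large scales. The catalytic class is governed by the non-explicit fixed point of [FS06].

Several ideas have precursors. For $N=\infty$, the identity between volatility and covariance goes back to [BCGH95]; see [FS06, Section 2.1]. The use of harmonic functions comes from [HS98, S00]. Dunlap and Gu [DGu22] and Dunlap and Graham [DGr23] use martingales in logarithmic time, and a flow whose self-similar solutions satisfy (1.1), for the two-dimensional stochastic heat equation. Their noise is Lipschitz and attenuated by a logarithmic factor, and ours need be neither. Our envelopes are modelled on the half-relaxed limits of Barles and Perthame [BP88].

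### 1.3 Outline

Section 2 defines the model and Section 3 states the theorems. Section 4 collects heat kernel estimates. Section 5 contains the key estimate. Section 6 proves the renormalization identity and treats the Fleming-Viot and isotropic classes. Section 7 treats correlated loci and catalytic models.

## 2 The model

Sections 2.1–2.3 describe the migration, the resampling and the environment. Section 2.4 defines the block averages.

### 2.1 Migration

Let $\Omega$ be a countable set with origin $0$, and let $a(x,y)$ be symmetric irreducible jump rates with $\sup_x\sum_ya(x,y)<\infty$. Write $Af(x)=\sum_ya(x,y)[f(y)-f(x)]$ and $P_t=e^{tA}$, with kernel $p_t(x,y)$. Put
$$\kappa(t)=p_t(0,0),\qquad G(t)=1+\int_0^t\kappa(2u)\,\mathrm du. \tag{2.1}$$
We consider three geographies.

**(I) Lattice.** $\Omega=\mathbb Z^2$, $a(x,y)=a(0,y-x)$ and $\sum_xa(0,x)|x|^2<\infty$.

**(II) Random conductances.** $\Omega=\mathbb Z^2$, and the jumps are nearest-neighbour, with rates that are i.i.d. over the edges and take values in $[\lambda,1]$ for some $\lambda>0$.

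**(III) Hierarchical group.** $\Omega=\Omega_N=\bigoplus_{l\ge0}\mathbb Z/N\mathbb Z$, with $N\ge2$ fixed. The $k$-block $B_k(x)$ consists of the sites that agree with $x$ in all coordinates $l\ge k$. For each $k\ge1$, the walk jumps at rate $c_{k-1}/N^{k-1}$ to a uniform site of its $k$-block. With $\sigma_k=\sum_{l<k}1/c_l$, we assume that
$$c_{k+1}/c_k\to1,\qquad\sigma_k\to\infty,\qquad\log\sigma_k=o(c_k\sigma_k). \tag{2.2}$$
This holds for every regularly varying sequence with $\sum_k1/c_k=\infty$.

### 2.2 Resampling

Fix a compact convex set $K\subset\mathbb R^d$.

**Definition 2.1 (System).** A *system* is a process $X=(X_t(x))_{x\in\Omega,\,t\ge0}$ with càdlàg $K$-valued components, adapted to a filtration $(\mathcal F_t)$, such that
$$M_t(x)=X_t(x)-X_0(x)-\int_0^tAX_s(x)\,\mathrm ds$$
are martingales satisfying
$$[M^i(x),M^j(y)]=0\quad(x\ne y),\qquad\langle M^i(x),M^j(x)\rangle_t=\int_0^t\Gamma^{ij}_s(x)\,\mathrm ds \tag{2.3}$$
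for some predictable matrices $\Gamma_s(x)$. □

No upper bound on $\Gamma$ is assumed. Examples are the multi-type voter model, interacting Cannings processes with resampling in single colonies, and every $K$-valued weak solution of
$$\mathrm dX_t(x)=AX_t(x)\,\mathrm dt+\sqrt{\rho(x)}\,w(X_t(x))^{1/2}\,\mathrm dW_t(x),$$
where the $W(x)$ are independent Brownian motions. Uniqueness of the solution is not needed.

### 2.3 The random environment

The resampling environment is a stationary random field $(\rho(x))_{x\in\Omega}$ with values in $(0,\infty)$. We impose no moment or mixing condition. The field $\rho$ and the conductances in (II) are kept fixed. All results hold for almost every realization, simultaneously for all systems.

Let $K_0\subset K$ be closed. A system is *non-degenerate off $K_0$* if
$$\operatorname{tr}\Gamma_t(x)\ge\rho(x)\,\varphi(X_t(x)) \tag{2.4}$$
for some continuous $\varphi\ge0$ that is positive on $K\setminus K_0$.

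### 2.4 Block averages

In (I) and (II), let $B(T)$ be the ball of radius $\sqrt T$ around $0$. In (III), let $B(T)=B_k(0)$, with $k$ the largest integer such that $N^k/c_k\le T$. The *block average* is
$$\Theta_t(T)=\frac1{|B(T)|}\sum_{x\in B(T)}X_t(x).$$
For $\tau\ge0$, define $T_\tau=T_\tau(t)$ by $G(T_\tau)=1\vee e^{-\tau}G(t)$, and put
$$Y^t_\tau=P_{T_\tau}X_{t-T_\tau}(0)=\mathbb E[X_t(0)\mid\mathcal F_{t-T_\tau}]. \tag{2.5}$$
This martingale in $\tau$ takes the place of the interaction chain of the mean-field theory.

**Definition 2.2 (Diffusive clustering).** Suppose that $P_tX_0(0)\to\theta\in K$ in probability as $t\to\infty$. Let $Y$ be the diffusion in $K$ with generator $\frac12\sum_{i,j}w^*_{ij}\partial_i\partial_j$ and $Y_0=\theta$. The system *clusters diffusively with matrix $w^*$* if $Y^t\Rightarrow Y$ in the Skorohod topology, and
$$\big(\Theta_t(T^1),\dots,\Theta_t(T^n),(X_t(x))_{x\in\Omega}\big)\Longrightarrow\big(Y_{\tau_1},\dots,Y_{\tau_n},(Y_\infty)_{x\in\Omega}\big) \tag{2.6}$$
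whenever $T^i=T^i(t)$ satisfy $G(T^i)/G(t)\to e^{-\tau_i}$ with $\tau_i\in(0,\infty)$. □

The condition on $X_0$ holds, for instance, when the initial state is i.i.d. with mean $\theta$. In (I) and (II) we have $G(t)\sim c\log t$, so the radius $t^{\alpha/2}$ corresponds to $\tau=\log(1/\alpha)$.

## 3 Main theorems

Section 3.1 states the general identity, and Section 3.2 the four universality theorems. Section 3.3 specializes to the hierarchical Cannings process. Section 3.4 discusses the role of the environment.

### 3.1 The renormalization identity

Define probability weights $\pi_u(x)=p_u(0,x)^2/\kappa(2u)$ and the *empirical covariance*
$$\mathcal C^t_\tau=\sum_x\pi_{T_\tau}(x)\big(X_{t-T_\tau}(x)-Y^t_\tau\big)^{\otimes2}.$$

**Theorem 3.1 (Volatility equals empirical covariance).** In (I)–(III), the following hold as $t\to\infty$, also when the system depends on $t$.

- (a) The processes $Y^t$ are tight, and all limit points are continuous martingales.
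- (b) If $G(T)/G(t)\to e^{-\tau}$ with $\tau\in(0,\infty)$, then $\Theta_t(T)-Y^t_\tau\to0$ in $L^2$.
- (c) For $0\le\tau<\tau'$,
$$\mathbb E\Big[(Y^t_{\tau'}-Y^t_\tau)^{\otimes2}-\int_\tau^{\tau'}\mathcal C^t_\sigma\,\mathrm d\sigma\ \Big|\ \mathcal F_{t-T_\tau}\Big]\to0\quad\text{in }L^\infty.\qquad\square$$

### 3.2 Universality classes

In this section we assume that $P_tX_0(0)\to\theta$ in probability.

**Theorem 3.2 (Fleming-Viot class).** Consider (I), (II) or (III), and let $K=\{z\in[0,1]^d:\sum_iz_i=1\}$. Every system that is non-degenerate off the vertices of $K$ clusters diffusively with matrix
$$w^*_{ij}(z)=z_i(\delta_{ij}-z_j).\qquad\square$$

**Theorem 3.3 (Isotropic class).** Consider (I), (II) or (III), and let $K$ have non-empty interior. Let $X$ be a system with continuous paths that is non-degenerate off $\partial K$, and for which each $\Gamma_t(x)$ is a multiple of the identity matrix $I$. Then $X$ clusters diffusively with matrix $w^*=g^*I$, where
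$$\tfrac12\Delta g^*=-1\ \text{ in the interior of }K,\qquad g^*=0\ \text{ on }\partial K.\qquad\square$$

In the next two theorems we take $\rho\equiv1$ in (2.4). The resampling may still depend on space and time within the stated bounds. Write $h(z)=z(1-z)$.

**Theorem 3.4 (Correlated loci).** Consider (I) or (III), and let $K=[0,1]^d$. Let $X$ be non-degenerate off $\{0,1\}^d$, and suppose that for some $\vartheta<1$,
$$|\Gamma^{ij}_t(x)|\le\vartheta\sqrt{\Gamma^{ii}_t(x)\Gamma^{jj}_t(x)},\qquad i\ne j. \tag{3.1}$$
Then $X$ clusters diffusively with matrix $w^*(z)=\operatorname{diag}(h(z_1),\dots,h(z_d))$. In particular, the limiting coordinates are independent. □

The condition $\vartheta<1$ cannot be dropped, as two identical coordinates show. For the mean-field flow on the square, attraction of non-diagonal matrices to this fixed point was observed numerically in [FS06, Section 2.2].

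By [FS06, Theorem 1.4 and the subsequent discussion], there is a Lipschitz function $p^*:[0,1]\to[0,1]$ that solves
$$\tfrac12h\,(p^*)''+p^*(1-p^*)=0\ \text{ on }(0,1),\qquad p^*(0)=0,\quad p^*(1)=1. \tag{3.2}$$
This function first appeared in [GKW01].

**Theorem 3.5 (Catalytic class).** Consider (I), and let $K=[0,1]^2$. Let $X=(X^1,X^2)$ be non-degenerate off $K_0=(\{0\}\times[0,1])\cup\{(1,0),(1,1)\}$. Suppose that $X^1$ has continuous paths and that, for some $\nu>0$,
$$\Gamma^{12}_t(x)=0,\qquad\Gamma^{11}_t(x)\ge\nu\,h(X^1_t(x)),\qquad\Gamma^{22}_t(x)\le\nu^{-1}X^1_t(x). \tag{3.3}$$
Then $X$ clusters diffusively with matrix
$$w^*(z)=\operatorname{diag}\big(h(z_1),\,p^*(z_1)h(z_2)\big).\qquad\square$$

This covers the catalytic Wright-Fisher diffusions of [FS06], in which $\Gamma^{22}=p(X^1)h(X^2)$ with $p\ge0$ Lipschitz and $p(0)=0<p(1)$. It also allows the reactant to influence the catalyst.

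All four matrices $w^*$ solve (1.1), by direct computation.

### 3.3 The hierarchical Cannings process for fixed $N$

The process of [GHK18] combines migration as in (III) with reshuffling and Cannings resampling in blocks. The resampling measures of the blocks form a stationary random environment and have positive total mass.

**Corollary 3.6 (Quenched cluster formation).** Consider this process with finitely many types, with resampling on the levels $0,\dots,k_0$ only, and with i.i.d. initial state. Assume (2.2). For almost every environment, as $j\to\infty$, the $k$-block averages at time $N^j/c_j$, with $\sigma_k/\sigma_j\to e^{-\tau}$ and $\tau\in(0,\infty)$, converge jointly to the diffusion of Theorem 3.2 at the times $\tau$. □

All three diffusive regimes of [GHK18] occur:

| Regime | $c_k$ | $k$ | $\tau$ |
|---|---|---|---|
| fast | $\exp(-k^b)$, $0<b<\frac12$ | $j-\alpha j^{1-b}$ | $b\alpha$ |
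| moderate | $(k+1)^b$, $b<1$ | $(1-\alpha)j$ | $(1-b)\log\frac1{1-\alpha}$ |
| slow | $k+1$ | $j^{1-\alpha}$ | $\log\frac1{1-\alpha}$ |

In [GHK18], where resampling acts on all levels and $N\to\infty$, the first two regimes are obtained in probability with respect to the environment, and the third is conjectured.

### 3.4 Summary of the effects of the random environment

**1.** Disorder in the resampling has no effect on the limit in Theorems 3.2–3.3, even when $\rho$ has infinite mean or takes arbitrarily small values.

**2.** Disorder in the migration changes the constant in $G(t)\sim c\log t$. This constant cancels from $\tau$, so the cluster exponents are unchanged.

**3.** An environment that is itself a clustering population does change the limit, as Theorem 3.5 shows.

**4.** We do not treat resampling on infinitely many hierarchical levels, or strongly recurrent migration. For general diffusion matrices, such as mutually catalytic ones, Theorem 3.1 applies but we do not identify the limit.

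## 4 Heat kernel estimates

In this section we collect the facts about the migration that are used in Sections 5–6. The symbols $C,c$ denote positive constants, and $\|\cdot\|$ is the $\ell^2$-norm. For large $T$ we abbreviate
$$r=T/G(T)^2,\qquad S=TG(T),\qquad\beta=T\kappa(T),\qquad G_r(y)=\int_0^rp_{2s}(y,y)\,\mathrm ds.$$

**Lemma 4.1 (Heat kernel).** In (I)–(III), for almost every environment, the following hold.

- **(H1)** $c\kappa(t)\le p_t(x,x)\le C\kappa(t)$ and $\kappa(t)\le C\kappa(2t)$, for all $x$ and $t$.
- **(H2)** $G(t)\to\infty$ and $G(t/G(t))\sim G(t)$.
- **(H3)** There are sets $\Omega_T\subset\Omega$ such that $G_r(y)/G(T)\to1$ uniformly in $y\in\Omega_T$, and $p_u(0,\Omega\setminus\Omega_T)=o(1/G(T))$ uniformly in $u\in[T,3T]$.
- **(H4)** $\sum_xp_u(0,x)\,\|p_s(x,\cdot)-p_s(0,\cdot)\|_1\to0$ as $s/u\to\infty$, uniformly in $u\ge1$.
- **(H5)** For large $T$, the uniform distribution on $B(T)$ is at most $Cp_T(0,\cdot)$.
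- **(H6)** $\lim_{\delta\downarrow0}\limsup_{u\to\infty}p_u(0,\{\rho<\delta\})=0$. □

*Proof.* **(I).** The local central limit theorem gives $\kappa(t)\sim c/t$. This yields (H1), (H2), and (H3) with $\Omega_T=\Omega$. The same theorem gives (H5), and shows that $p_s(x,\cdot)$ is within $o(1)$ in $\ell^1$ of a centred Gaussian density when $|x|=o(\sqrt s)$. Since $p_u(0,\cdot)$ is tight on scale $\sqrt u$, we get (H4).

A Gaussian density is a mixture of uniform densities on ellipses. By the ergodic theorem, $p_u(0,\{\rho<\delta\})$ therefore converges to the probability of $\{\rho(0)<\delta\}$ given the invariant $\sigma$-field. This gives (H6).

**(II).** We have $p_t(x,x)\asymp1/(1+t)$ uniformly in $x$ [D99], which gives (H1) and (H2). By Dario and Gu [DaG21, Theorem 1], there are a Gaussian kernel $\bar p$, an exponent $s>0$, and random times $\mathcal T(y)$ with $\mathbb P(\mathcal T(y)\ge n)\le Ce^{-n^s/C}$, such that
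$$|p_t(y,x)-\bar p_t(x-y)|\le Ct^{-5/4}e^{-|x-y|^2/Ct},\qquad t\ge\mathcal T(y)\vee|x-y|.$$
By Borel-Cantelli, $\max_{|y|\le T}\mathcal T(y)\le(\log T)^C$ for large $T$. Hence $G_r(y)=c\log r+O(\log\log T)$ on $\Omega_T=\{|y|\le T\}$, with $c$ independent of $y$. Summing the displayed estimate gives $p_u(0,\Omega\setminus\Omega_T)=O(T^{-1/4})$. This proves (H3), and (H4)–(H6) follow as in (I).

**(III).** Jumps of level above $k$ occur at rate
$$m_k=\sum_{l\ge k}c_lN^{-l}\sim\frac N{N-1}\,c_kN^{-k}.$$
The highest level $L_t$ used up to time $t$ satisfies $\mathbb P(L_t\le k)=e^{-m_kt}$. Given $L_t=k$, the walk is uniform on the $k$-block of its starting point. Hence
$$\kappa(t)=(1-N^{-1})\sum_{k\ge0}N^{-k}e^{-m_kt}.$$
For $t\asymp N^k/c_k$ this gives $\kappa(t)\asymp N^{-k}$, $G(t)\sim\frac12(1-N^{-1})^2\sigma_k$ and $\mathbb P(L_t=k)\ge c$. So (H1) and (H5) hold.

By (2.2), the increments of $(\log\sigma_k)^2$ tend to zero. Therefore $\sigma_{k-l}\sim\sigma_k$ for $l=O(\log\sigma_k)$, which is (H2). Then (H3) holds with $\Omega_T=\Omega$.

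The sum in (H4) is at most $2m_ju+2e^{-m_{j-1}s}$ for every $j\ge1$, and we choose $m_j\asymp(us)^{-1/2}$. Finally, $p_u(0,\cdot)$ is a mixture of uniform distributions on blocks, so (H6) follows from the ergodic theorem. ∎

By (H2), $G$ is slowly varying and $r\to\infty$. Iterating (H2) and using (H1), we obtain
$$G(r)\sim G(T)\sim G(S),\qquad\frac\beta{G(T)}\asymp\log\frac{G(2T)}{G(T)}\to0. \tag{4.1}$$
Moreover, $p_t(x,y)\le\sqrt{p_t(x,x)p_t(y,y)}\le C\kappa(t)$.

## 5 The noise on two scales

In this section we compare the contributions of the noise to a block average and to a single colony. All constants and error terms depend only on $K$ and the migration.

If $X$ is a system and $E\in\mathcal F_s$ has positive probability, then $(X_{s+t})_{t\ge0}$ under $\mathbb P(\cdot\mid E)$ is again a system. We call this a *restart*. It turns every bound on an expectation that is uniform in the system into an almost sure bound on a conditional expectation.

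### 5.1 Variance formula

Fix a time $t$ and a unit vector $e\in\mathbb R^d$. Put $\xi=e\cdot X$. Put $\gamma_v(y)=\mathbb E[e\cdot\Gamma_{t-v}(y)e]$ for $v\le t$, and $\gamma_v(y)=0$ for $v>t$.

Let $b$ be a probability distribution on $\Omega$. Since $A$ is symmetric and bounded on $\ell^1$, integration by parts gives
$$\mathrm d\langle P_{t'-s}b,\xi_s\rangle=\sum_yP_{t'-s}b(y)\,\mathrm d(e\cdot M_s(y)),\qquad s\le t'.$$
By (2.3), for $0\le u\le u'\le t$,
$$\mathbb E\big[(\langle b,\xi_{t-u}\rangle-\langle P_{u'-u}b,\xi_{t-u'}\rangle)^2\big]=\int_u^{u'}\sum_yP_{v-u}b(y)^2\,\gamma_v(y)\,\mathrm dv. \tag{5.1}$$
The left-hand side is at most $(\operatorname{diam}K)^2$.

The increments of $M(y)$ over bounded time intervals are bounded, so $\int_v^{v+2}\gamma_{v'}(y)\,\mathrm dv'\le C$. On an interval of length between $1$ and $2$ we have $\sup f^2\le2\int(f^2+f'^2)$. Hence, for every interval $I$ of length at least $1$ and every $f\in C^1(I)$,
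$$\int_If(v)^2\gamma_v(y)\,\mathrm dv\le C\int_I\big(f(v)^2+f'(v)^2\big)\,\mathrm dv. \tag{5.2}$$
Since $A$ is bounded on $\ell^2$, it follows that
$$\int_I\sum_yP_vb(y)^2\,\gamma_v(y)\,\mathrm dv\le C\,|I|\,\|P_{\inf I}\,b\|^2. \tag{5.3}$$

### 5.2 The key estimate

Fix $x_0\in\Omega$ and put $\psi_u=p_u(x_0,\cdot)$. Define
$$Q=\int_T^{2T}\sum_y\psi_v(y)^2\gamma_v(y)\,\mathrm dv,$$
$$J=\int_T^{2T}\sum_x\psi_u(x)^2\Big[\int_0^r\sum_yp_s(x,y)^2\gamma_{u+s}(y)\,\mathrm ds\Big]\mathrm du.$$
By (5.1), $Q$ is the variance gained by a block average between the scales $T$ and $2T$. The bracket in $J$ is the variance gained by the colony at $x$ during a time interval of length at most $r$.

**Proposition 5.1 (Key estimate).** For large $T$, and all $t$ and $x_0$, we have $Q\le C\beta/G(T)$. For $x_0=0$,
$$G(T)\,Q=J+o(\beta),\qquad T\to\infty,$$
uniformly in $t$ and in the system. □

*Proof.* The proof comes in three steps.

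**Step 1.** The bracket in $J$ is at most $(\operatorname{diam}K)^2$, and $\|\psi_u\|^2=p_{2u}(x_0,x_0)$. Hence $J\le C\beta$.

Let $J'$ be obtained from $J$ by replacing $\psi_u(x)$ with $\psi_{u+s}(y)$ inside the integrals. By the triangle inequality, $|\sqrt J-\sqrt{J'}|^2\le D$, where
$$D=\int_0^r\sum_{x,y}p_s(x,y)^2\int_T^{2T}\big(\psi_u(x)-P_s\psi_u(y)\big)^2\gamma_{u+s}(y)\,\mathrm du\,\mathrm ds.$$

**Step 2.** To bound $D$, use $p_s(x,y)^2\le C\kappa(s)p_s(x,y)$ and apply (5.2) in the variable $u$. The $u$-derivative of $\psi_u(x)-P_s\psi_u(y)$ has the same form, with $A\psi_u$ in place of $\psi_u$. For every $f\in\ell^2$,
$$\sum_{x,y}p_s(x,y)\big(f(x)-P_sf(y)\big)^2=\|f\|^2-\|P_sf\|^2.$$
By the spectral theorem, replacing $f$ with $Af$ multiplies the right-hand side by at most $\|A\|^2$. Therefore
$$D\le C\int_0^r\kappa(s)\int_T^{2T}\big(\|\psi_u\|^2-\|\psi_{u+s}\|^2\big)\,\mathrm du\,\mathrm ds.$$
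The inner integral telescopes and is at most $s\|\psi_T\|^2$. So
$$D\le CG(T)\,r\kappa(T)=C\beta/G(T).$$
Together with $J\le C\beta$, this gives $|J-J'|\le C\beta/\sqrt{G(T)}$.

**Step 3.** Summing over $x$ and putting $v=u+s$, we find
$$J'=\int\sum_y\psi_v(y)^2\gamma_v(y)\Big[\int_0^r1_{\{v-s\in[T,2T]\}}\,p_{2s}(y,y)\,\mathrm ds\Big]\mathrm dv.$$
The bracket equals $G_r(y)$ for $v\in[T+r,2T]$, vanishes for $v\notin[T,2T+r]$, and never exceeds $CG(T)$. By (5.3), the two boundary intervals of length $r$ contribute at most $CG(T)r\kappa(T)$. Hence
$$\int_T^{2T}\sum_yG_r(y)\,\psi_v(y)^2\gamma_v(y)\,\mathrm dv=J+O\big(\beta/\sqrt{G(T)}\big). \tag{5.4}$$
By (H1) and (4.1), $G_r(y)\asymp G(T)$ uniformly in $y$. This proves the first claim.

Now let $x_0=0$. For $v\in[n,n+1]$ we have $\psi_v(y)\le C\psi_{n+1}(y)$, because the jump rates are bounded. Also $\int_n^{n+1}\gamma_v(y)\,\mathrm dv\le C$. So the sites outside $\Omega_T$ contribute to $Q$ at most
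$$C\kappa(T)\,T\sup_{u\in[T,3T]}p_u(0,\Omega\setminus\Omega_T)=o(\beta/G(T)).$$
On $\Omega_T$ we may replace $G_r(y)$ in (5.4) by $(1+o(1))G(T)$. This proves the second claim. ∎

### 5.3 Slow variation of the block averages

Sum the first claim of Proposition 5.1 over dyadic intervals and over a basis of vectors $e$, and use (4.1). For all $x$, all large $u$ and all $u\le u'\le t$, this gives
$$\mathbb E\big|P_uX_{t-u}(x)-P_{u'}X_{t-u'}(x)\big|^2\le C\log\frac{G(2u')}{G(u)}. \tag{5.5}$$

**Lemma 5.2 (Local constancy).** Let $s\ge S$ and $u\in[T,2T]$, and put $U=P_SX_{s-S}(0)$. Then, uniformly as $T\to\infty$,
$$\sum_xp_u(0,x)\,\mathbb E|P_rX_{s-r}(x)-U|^2\to0,\qquad\mathbb E|P_uX_s(0)-U|^2\to0.\qquad\square$$

*Proof.* By (5.5) and (4.1), $P_rX_{s-r}(x)$ is close in $L^2$ to $P_SX_{s-S}(x)$, uniformly in $x$. For the same reason, $P_uX_s(0)$ is close in $L^2$ to
$$P_{u+S}X_{s-S}(0)=\sum_xp_u(0,x)\,P_SX_{s-S}(x).$$
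Since $S/u\to\infty$, both claims follow from (H4). ∎

## 6 Identification of the limit

In Section 6.1 we prove Theorem 3.1. In Section 6.2 we turn bounds on single colonies into bounds on the limit. In Section 6.3 we prove Theorems 3.2–3.3 and Corollary 3.6.

### 6.1 Proof of Theorem 3.1

**(a)** By (5.5) and a restart, locally uniformly in $\tau\le\tau'$,
$$\mathbb E\big[|Y^t_{\tau'}-Y^t_\tau|^2\mid\mathcal F_{t-T_\tau}\big]\le C(\tau'-\tau)+o(1). \tag{6.1}$$
Tightness follows from [EK86, Theorem 3.8.6 and Remark 3.8.7]. By (2.3), no two colonies jump simultaneously. The jumps of $Y^t$ on $[0,\tau]$ are therefore at most $C\kappa(T_\tau)\to0$, so all limit points are continuous. They are martingales because $K$ is bounded.

**(b)** Let $b$ be uniform on $B(T)$. By (5.1), (5.3) and (H5),
$$\mathbb E|\Theta_t(T)-\langle b,P_rX_{t-r}\rangle|^2\le Cr\|b\|^2\le Cr\kappa(T)\to0.$$
For large $t$ we have $S\le t$, because $G(S)\sim e^{-\tau}G(t)$. By (H5) and Lemma 5.2, $\langle b,P_rX_{t-r}\rangle$ is close in $L^2$ to $P_SX_{t-S}(0)$. By (5.5), the latter is close to $Y^t_\tau$.

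**(c)** Put $Z(u)=P_uX_{t-u}(0)$ and $\Delta(u,x)=X_{t-u}(x)-P_rX_{t-u-r}(x)$. Suppose that $t\ge3S$. Proposition 5.1, (5.1) and polarization give
$$\begin{aligned}\mathbb E\big[(Z(T)-Z(2T))^{\otimes2}\big]&=\int_T^{2T}\sum_x\pi_u(x)\,\mathbb E\big[\Delta(u,x)^{\otimes2}\big]\,\mathrm d\log G(u)\\&\quad+o\Big(\log\frac{G(2T)}{G(T)}\Big).\end{aligned} \tag{6.2}$$
Here we used $\mathrm d\log G(u)=\kappa(2u)\,\mathrm du/G(u)$ and (4.1). Since $\pi_u\le Cp_u(0,\cdot)$, Lemma 5.2 allows us to replace $\Delta(u,x)$ by $X_{t-u}(x)-Z(u)$.

Restart at time $t-T_\tau$. Cover $[T_{\tau'},T_\tau]$ from the left by intervals $[T,2T]$, for as long as $3TG(T)\le T_\tau$, and sum (6.2) over these intervals. By (4.1), the part that is left over corresponds to a $\tau$-interval of length $o(1)$. By (6.1), it contributes $o(1)$. This proves (c). ∎

### 6.2 From single colonies to block averages

A *class* $\mathcal S$ is a collection of systems that is closed under restarts and satisfies (2.4) with the same $\rho$, $\varphi$ and $K_0$. The hypotheses of each of Theorems 3.2–3.5 define a class. A *limit process* of $\mathcal S$ is a weak limit of processes $Y^{t_n}$ built from systems $X^n\in\mathcal S$, with $t_n\to\infty$. For symmetric matrices we write $R:R'=\operatorname{tr}(RR')$.

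**Lemma 6.1 (Transfer).** Let $R$ be a symmetric matrix, and let $F,f$ be continuous functions on $K$ with $f=0$ on $K_0$. Suppose that, uniformly over $\mathcal S$ and $x$, as $s\to\infty$,
$$R:\operatorname{Cov}(X_s(x)\mid\mathcal F_0)\le F(P_sX_0(x))+\mathbb E[f(X_s(x))\mid\mathcal F_0]+o(1). \tag{6.3}$$
Then every limit process satisfies $R:\mathrm d\langle Y\rangle_\tau\le F(Y_\tau)\,\mathrm d\tau$. □

*Proof.* Restarting at time $t-u-r$, we get
$$R:\mathbb E[\Delta(u,x)^{\otimes2}]\le\mathbb EF(P_rX_{t-u-r}(x))+\mathbb Ef(X_{t-u}(x))+o(1).$$
Insert this into (6.2). By Lemma 5.2, the $\pi_u$-average of the first term is $\mathbb EF(Z(u))+o(1)$.

For every $\varepsilon>0$ we have $|f|\le\varepsilon+C_\varepsilon\varphi$. Where $\rho(x)\ge\delta$, we have $\varphi(X(x))\le\delta^{-1}\operatorname{tr}\Gamma(x)$. The bound on $Q$ in Proposition 5.1 therefore yields
$$\frac1\beta\int_T^{2T}\sum_xp_u(0,x)^2\,\mathbb E|f(X_{t-u}(x))|\,\mathrm du\le C\varepsilon+C\sup_{u\ge T}p_u(0,\{\rho<\delta\})+\frac{C\,C_\varepsilon}{\delta\,G(T)}.$$
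By (H6), the left-hand side tends to zero. So the second term is absorbed into the error in (6.2).

Summing over dyadic intervals as before, we obtain
$$\mathbb E\Big[R:(Y^t_{\tau'}-Y^t_\tau)^{\otimes2}-\int_\tau^{\tau'}F(Y^t_\sigma)\,\mathrm d\sigma\ \Big|\ \mathcal F_{t-T_\tau}\Big]\le o(1).$$
Test this against non-negative continuous functions of the past and pass to the limit. It follows that $R:\langle Y\rangle_\tau-\int_0^\tau F(Y_\sigma)\,\mathrm d\sigma$ is a supermartingale. Being continuous and of finite variation, it is non-increasing. ∎

**Lemma 6.2 (Criterion for diffusive clustering).** Let $w^*$ be continuous, with uniqueness for its martingale problem in $K$. Suppose that every limit process of $\mathcal S$ satisfies $\mathrm d\langle Y\rangle=w^*(Y)\,\mathrm d\tau$, and that uniformly
$$\operatorname{tr}\operatorname{Cov}(X_s(x)\mid\mathcal F_0)\le\operatorname{tr}w^*(P_sX_0(x))+o(1). \tag{6.4}$$
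Then every system in $\mathcal S$ with $P_tX_0(0)\to\theta$ in probability clusters diffusively with matrix $w^*$. □

*Proof.* Theorem 3.1(a,b) gives the convergence of $Y^t$ and of the block averages. Fix $x$. By (H4) with $u=1$, $P_{T_\tau}X_{t-T_\tau}(x)-Y^t_\tau\to0$ uniformly. Hence (6.4) gives
$$\limsup_{t\to\infty}\mathbb E|X_t(x)-Y^t_\tau|^2\le\mathbb E\operatorname{tr}w^*(Y_\tau).$$
The integral of the right-hand side over $\tau\in[0,\infty)$ equals $\mathbb E|Y_\infty-\theta|^2<\infty$. So it tends to zero along a sequence $\tau\to\infty$. Since $Y_\tau\to Y_\infty$, (2.6) follows. ∎

### 6.3 The Fleming-Viot and isotropic classes

In both classes $w^*$ vanishes on $K_0$. We show that
$$\operatorname{Cov}(X_s(x)\mid\mathcal F_0)=w^*(P_sX_0(x))-\mathbb E[w^*(X_s(x))\mid\mathcal F_0]. \tag{6.5}$$
Then Lemma 6.1, applied to all $R$, gives $\mathrm d\langle Y\rangle=w^*(Y)\,\mathrm d\tau$, and (6.4) holds as well. Besides (6.5), only uniqueness remains to be checked.

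*Proof of Theorem 3.2.* The map $z\mapsto z^{\otimes2}+w^*(z)$ is linear, which gives (6.5). The generator maps polynomials to polynomials of no higher degree. This determines all moments, and uniqueness follows. ∎

*Proof of Theorem 3.3.* Since $K$ is convex, $g^*$ is continuous on $K$. For a unit vector $e$, the function $H(z)=(e\cdot z)^2+g^*(z)$ is harmonic in the interior of $K$. For an interior point $z_0$, it is the uniform limit as $\lambda\uparrow1$ of the functions $H(z_0+\lambda(z-z_0))$, which are harmonic in a neighbourhood of $K$.

The process $u\mapsto P_{s-u}X_u(x)$ is a continuous $K$-valued martingale whose bracket is a multiple of $I$. Its image under $H$ is therefore a martingale. So $\mathbb E[H(X_s(x))\mid\mathcal F_0]=H(P_sX_0(x))$, which is (6.5).

Until it hits $\partial K$, a solution of the martingale problem is a Brownian motion time-changed by $g^*>0$, so its law is unique up to that time. Afterwards it stays in a supporting hyperplane, because a non-negative martingale is absorbed at zero. There $g^*=0$, so the solution is constant. ∎

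*Proof of Corollary 3.6.* Regard the $k_0$-blocks as colonies, with their block averages as states. Reshuffling, and migration on levels up to $k_0$, preserve these averages. The higher levels give migration of type (III) with coefficients $N^{-k_0}c_{k+k_0}$.

Each resampling event occurs inside one $k_0$-block and has mean zero, so we obtain a system. The events on level $k_0$ contribute a constant multiple of $\rho(x)w^*(X_t(x))$ to $\Gamma_t(x)$, where $\rho(x)$ is the total mass of the resampling measure of block $x$. Hence (2.4) holds, and Theorem 3.2 applies. ∎

## 7 Correlated loci and catalytic models

In this section we prove Theorems 3.4–3.5, for which we have no identity like (6.5). Section 7.1 introduces the envelopes. Section 7.2 treats correlated loci, and Sections 7.3–7.4 treat the catalytic class. The migration and the class $\mathcal S$ are now translation invariant.

### 7.1 Envelopes

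For a symmetric matrix $R$ and $z\in K$, define
$$V_R(z)=\sup\,\limsup_{n\to\infty}R:\operatorname{Cov}\big(X^n_{t_n}(0)\big).$$
The supremum runs over all $X^n\in\mathcal S$ and $t_n\to\infty$ such that $P_{t_n}X^n_0(0)\to z$ in probability, with $\sup\emptyset=-\infty$. By a diagonal argument, $V_R$ is upper semicontinuous, and the supremum is attained when it is finite.

**Proposition 7.1 (Dynamic programming).**

- (a) For every continuous $F\ge V_R$, (6.3) holds with $f=0$. Every limit process satisfies $R:\mathrm d\langle Y\rangle\le V_R(Y)\,\mathrm d\tau$.
- (b) If $V_R(z)>-\infty$, then there is a limit process with $Y_0=z$ such that
$$V_R(z)\le\mathbb E\big[R:\langle Y\rangle_\tau+V_R(Y_\tau)\big],\qquad\tau\ge0.\qquad\square$$

*Proof.* (a) Suppose that (6.3) fails. After a translation, there are $\varepsilon>0$, times $t_n\to\infty$, systems $X^n\in\mathcal S$, and events $E_n\in\mathcal F_0$ of positive probability on which
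$$R:\operatorname{Cov}(X^n_{t_n}(0)\mid\mathcal F_0)\ge F(P_{t_n}X^n_0(0))+\varepsilon.$$
Shrinking $E_n$ and passing to a subsequence, we may assume that $P_{t_n}X^n_0(0)$ converges to a point $z$ uniformly on $E_n$. Conditioning on $E_n$ gives $V_R(z)\ge F(z)+\varepsilon$, a contradiction. For the second claim, apply Lemma 6.1 to continuous functions that decrease to $V_R$.

(b) Take a sequence that attains $V_R(z)$ and along which $Y^{t_n}$ converges. We have
$$\operatorname{Cov}(X_t(0))=\operatorname{Cov}(Y^t_\tau)+\mathbb E\operatorname{Cov}(X_t(0)\mid\mathcal F_{t-T_\tau}).$$
The first term converges to $\mathbb E\langle Y\rangle_\tau$. Bound the second term by (a), and let $F$ decrease to $V_R$. ∎

### 7.2 Proof of Theorem 3.4

We may assume that $\vartheta>0$.

**Step 1: Marginals.** For each $i$,
$$\operatorname{Var}(X^i_s(x)\mid\mathcal F_0)=h(P_sX^i_0(x))-\mathbb E[h(X^i_s(x))\mid\mathcal F_0]. \tag{7.1}$$
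This gives (6.4). By Lemma 6.1, it also gives $\mathrm d\langle Y^i\rangle=h(Y^i)\,\mathrm d\tau$. Uniqueness for $w^*$ holds as in Theorem 3.2. By Lemma 6.2 and symmetry, it remains to prove that $\langle Y^1,Y^2\rangle=0$.

Put $\Psi_s(z)=(h(z_1)h(z_2))^s$. Let $W=V_R\vee V_{-R}\vee0$, where $R$ selects the $(1,2)$-entry. By (5.1), (3.1) and Cauchy-Schwarz, the correlation of $X^1_t(0)$ and $X^2_t(0)$ given $\mathcal F_0$ is at most $\vartheta$ in absolute value. Hence $W\le\vartheta\Psi_{1/2}$. By Proposition 7.1(a), every limit process satisfies
$$|\mathrm d\langle Y^1,Y^2\rangle|\le W(Y)\,\mathrm d\tau\le\vartheta\,\Psi_{1/2}(Y)\,\mathrm d\tau.$$

**Step 2: A Lyapunov function.** Put $v_i=(1-2z_i)/\sqrt{h(z_i)}$ and $|v|^2=v_1^2+v_2^2$. By Itô's formula, while $(Y^1,Y^2)$ lies in the open square, the drift of $\Psi_s(Y)$ is at most $\Psi_s$ times
$$-2s-\tfrac12s(1-s)|v|^2+\vartheta s^2|v_1v_2|\ \le\ -2s-\tfrac12s(1-s-\vartheta s)|v|^2.$$
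Choose $s=1/(1+\vartheta)>\frac12$ and put $\Psi=\Psi_{1/2}+\Psi_s$. The drift of $\Psi(Y)$ is at most
$$-\Psi-\tfrac18(1-\vartheta)|v|^2\,\Psi_{1/2}-(2s-1)\Psi_s\ \le\ -(1+\delta)\Psi$$
for some $\delta>0$. For $|v|\ge1$ the last inequality follows from $\Psi\le2\Psi_{1/2}$. For $|v|\le1$ it follows from $h(z_1),h(z_2)\ge\frac15$.

Once a coordinate reaches $0$ or $1$, $\Psi(Y)$ vanishes forever. By localization, for $Y_0=z$,
$$\mathbb E\int_0^\infty\Psi(Y_\tau)\,\mathrm d\tau\le\frac{\Psi(z)}{1+\delta}.$$

**Step 3: Contraction.** Let $\lambda\le1$ be the smallest constant such that $W\le\lambda\Psi$. Apply Proposition 7.1(b) to $\pm R$ and let $\tau\to\infty$. Since $\mathbb E\Psi(Y_\tau)\to0$, we get $W\le\lambda\Psi/(1+\delta)$. Hence $\lambda=0$, and so $\langle Y^1,Y^2\rangle=0$. ∎

### 7.3 Extinction of the catalyst

A catalyst of density $1/\log t$ can still move the reactant on large scales. We therefore need to show that a rare catalyst drops below this level. The proof combines a comparison argument in the spirit of [CFG96] with a coalescence estimate of the kind found in [BCG86, GLW07].

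**Lemma 7.2 (Extinction).** Consider systems as in Theorem 3.5, possibly depending on $t$, such that $\mathbb EP_tX^1_0(0)\to0$. Then, for every $\tau>0$, the first coordinate of $Y^t_\tau$ satisfies $(\log t)\,Y^{t,1}_\tau\to0$ in probability. □

*Proof.* Put $\ell=\log t$, $n=\lfloor\ell^2\rfloor$, $\eta=(\log\ell)/\ell$ and $T=T_\tau=t^{e^{-\tau}+o(1)}$. It suffices to show that $\mathbb E(1-Y^{t,1}_\tau)^n\to1$.

**Step 1: Comparison with a coalescent.** Let $\mathcal L$ be the generator of at most $n$ random walks in which each pair at the same site coalesces at rate $\nu$. For a configuration $\zeta$ of walks, put $D(X,\zeta)=\prod_{x\in\zeta}(1-X^1(x))$, with sites counted with multiplicity.

By Itô's formula and (3.3), $D(X_s,\zeta)-\int_0^s\mathcal LD(X_u,\cdot)(\zeta)\,\mathrm du$ is a submartingale. Since $\mathcal L$ is a bounded Markov generator, it follows that
$$\mathbb ED(X_s,\cdot)\ge e^{s\mathcal L}\,\mathbb ED(X_0,\cdot).$$
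Start $n$ walks at $0$, independently of $X$, and switch on the coalescence at time $T$. Let $\zeta_u$ be their configuration at time $u$. Then
$$1-\mathbb E(1-Y^{t,1}_\tau)^n\le\mathbb E\sum_{x\in\zeta_t}X^1_0(x). \tag{7.2}$$

**Step 2: Coalescence in one time step.** Put $u_j=T\ell^{12j}$. Let $j_*$ be the largest $j$ with $u_{j+1}\le t$, so that $j_*\ge c_\tau/\eta$ for some $c_\tau>0$. Let $E_j$ be the event that all walks are within distance $\sqrt{u_j}\,\ell^5$ of $0$ at time $u_j$. By Chebyshev's inequality, $\mathbb P(E_j^c)\le C\ell^{-8}$.

Condition on $\zeta_{u_j}$ and assume $E_j$. Select $k$ of the walks, with $2\le k\le\eta^{-1/2}$, and let them move independently. Let $L_{ii'}$ be the time that walks $i$ and $i'$ spend together during $u_j+[u_j\ell^{10},u_j\ell^{11}]$, which ends before $u_{j+1}$. The local central limit theorem and the Markov property give
$$\mathbb EL_{ii'}\asymp\log\ell,\qquad\mathbb EL_{ii'}^2\le C\ell\log\ell.$$
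For two distinct pairs, the expectation of the product is at most $C(\log\ell)^2$. Indeed, one walk of the second pair is independent of all other walks involved, and at time $u_j+v$ it occupies any given site with probability at most $C/v$.

Hence $L=\sum_{i<i'}L_{ii'}$ satisfies $\mathbb EL\ge ck^2\log\ell$ and $\mathbb EL^2\le Ck^2\ell\log\ell$. By the Paley-Zygmund inequality, a coalescence occurs among the $k$ walks before time $u_{j+1}$ with probability at least
$$\mathbb E(1-e^{-\nu L})\ge ck^2\eta.$$

**Step 3: Iteration.** Let $n_j=|\zeta_{u_j}|$, and suppose that $n_j\ge2$. Form $\lfloor n_j/k\rfloor$ disjoint groups of size $k=n_j\wedge\lfloor\eta^{-1/2}\rfloor$. Since $n_j\le\ell^2$, we have $k\ge n_j^{1/5}$ for large $t$.

The restriction of the coalescent to a group is again a coalescent, and coalescence between groups only lowers the total number of walks. On $E_j$, the expected loss in one step is therefore at least $c\eta n_jk\ge c\eta n_j^{6/5}$. By Jensen's inequality, $\mu_j=\mathbb En_j-1$ satisfies
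$$\mu_{j+1}\le\mu_j-c\eta\,\mu_j^{6/5}+C\ell^{-5}.$$
The sequence $\mu_j$ is non-increasing. As long as $\mu_j\ge1$, the quantity $\mu_j^{-1/5}$ increases by at least $c'\eta$ per step. Hence $\mathbb En_{j_*}\le C_\tau$, uniformly in large $t$.

On $E_{j_*}$, every walk is within distance $\sqrt t/\ell$ of $0$ at time $u_{j_*}\le t\ell^{-12}$. The conditional law of its position at time $t$ is therefore within $o(1)$ of $p_t(0,\cdot)$ in total variation. So the right-hand side of (7.2) is at most
$$C_\tau\big(\mathbb EP_tX^1_0(0)+o(1)\big)+n\,\mathbb P(E_{j_*}^c)\to0.\qquad∎$$

### 7.4 Proof of Theorem 3.5

Superscripts denote coordinates. By (7.1) and Lemma 6.1, the first coordinate $Y^1$ of every limit process is a Wright-Fisher diffusion in the filtration of $Y$. Since $\Gamma^{12}=0$, the same lemma gives $\langle Y^1,Y^2\rangle=0$.

Let $R$ select the $(2,2)$-entry. Put $V^+=V_R\vee0$ and $V^-=(-V_{-R})\wedge h(z_2)$, so that $0\le V^\pm\le h(z_2)$. Define Borel functions $q^\pm:[0,1]\to[0,1]$ by
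$$q^+(z_1)=\sup_{0<z_2<1}\frac{V^+(z)}{h(z_2)},\qquad q^-(z_1)=\inf_{0<z_2<1}\frac{V^-(z)}{h(z_2)}.$$
By Proposition 7.1(a),
$$q^-(Y^1)h(Y^2)\,\mathrm d\tau\le\mathrm d\langle Y^2\rangle\le q^+(Y^1)h(Y^2)\,\mathrm d\tau. \tag{7.3}$$
We show that $q^+\le p^*\le q^-$.

**Step 1: Boundary values.** By (5.1) and (3.3),
$$\operatorname{Var}(X^2_t(0)\mid\mathcal F_{t-T})\le\frac1\nu\int_0^T\sum_yp_u(0,y)^2\,P_{T-u}X^1_{t-T}(y)\,\mathrm du\le CG(T)\,P_TX^1_{t-T}(0).$$
Take any sequence in the definition of $V_R(0,z_2)$. By (6.1),
$$\operatorname{Var}X^2_t(0)\le C\tau+\mathbb E\big[1\wedge CG(t)Y^{t,1}_\tau\big]+o(1).$$
By Lemma 7.2 the middle term tends to zero. Letting $\tau\downarrow0$, we obtain $q^+(0)=0$.

Next, the function $f(z)=(h(z_2)-(1-z_1))\vee0$ vanishes on $K_0$, and $h(z_2)\le1-z_1+f(z)$. By (7.1) and Lemma 6.1,
$$\mathrm d\langle Y^2\rangle\ge\big(h(Y^2)-(1-Y^1)\big)\,\mathrm d\tau.$$
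If $Y^1_0=1$, then $Y^1\equiv1$. In that case $\mathbb Eh(Y^2_\tau)\to0$, and hence $\mathbb E\langle Y^2\rangle_\tau\to h(z_2)$. Proposition 7.1(b), applied to $-R$, now gives $q^-(1)=1$.

**Step 2: Sub- and supersolutions.** Let $\omega$ be the absorption time of $Y^1$. For Borel $q:[0,1]\to[0,1]$, define
$$\Phi q(z_1)=1-\mathbb E_{z_1}\Big[e^{-\int_0^\omega q(Y^1_\sigma)\,\mathrm d\sigma};\ Y^1_\omega=0\Big].$$
We claim that $q^+\le\Phi q^+$ and $q^-\ge\Phi q^-$.

Fix $z$ with $0<z_2<1$ and $V_R(z)>-\infty$; otherwise there is nothing to prove. Take the limit process of Proposition 7.1(b). Since $\mathbb E\langle Y^2\rangle_\tau=h(z_2)-\mathbb Eh(Y^2_\tau)$, we have
$$h(z_2)-V^+(z)\ge\mathbb E\big[h(Y^2_\tau)\,(1-q^+(Y^1_\tau))\big]. \tag{7.4}$$
By (7.3), $U_\sigma=h(Y^2_\sigma)\exp\int_0^\sigma q^+(Y^1)$ is a submartingale, whose martingale part is an integral against $Y^2$. Let $U'_\sigma$, $\sigma\le\tau$, be the non-negative martingale with terminal value
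$$U'_\tau=(1-q^+(Y^1_\tau))\exp\Big[-\int_0^\tau q^+(Y^1)\Big].$$
By the martingale representation property of the Wright-Fisher diffusion, $U'$ is an integral against $Y^1$. It is thus orthogonal to $U$, so $UU'$ is a submartingale. Hence the right-hand side of (7.4) is at least $h(z_2)\,\mathbb EU'_\tau$.

Since $q^+(0)=0$, we have $\liminf_{\tau\to\infty}\mathbb EU'_\tau\ge1-\Phi q^+(z_1)$. This proves $q^+\le\Phi q^+$. For $q^-$, use $-R$. All inequalities are then reversed, and $q^-(1)=1$ removes the contribution of absorption at $1$.

**Step 3: Comparison.** We show that $q_1\le\Phi q_1$ and $q_2\ge\Phi q_2$ imply $q_1\le q_2$. The map $\Phi$ is increasing and concave, and $\Phi0(z)=z$.

The Green function of the Wright-Fisher diffusion is $2(z\wedge y)(1-z\vee y)/h(y)$. It is at most $2z/y$, and its integral over $y$ is at most $C\sqrt z$. Since $\Phi q(z)\le z+\mathbb E_z\int_0^\omega q(Y^1_\sigma)\,\mathrm d\sigma$, we get $\Phi1(z)\le C\sqrt z$, and then
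$$q_1(z)\le\Phi\Phi1(z)\le z+2Cz\int_0^1y^{-1/2}\,\mathrm dy=C'z.$$
Let $\lambda$ be the largest number in $[0,1]$ such that $\lambda q_1\le q_2$. By concavity,
$$q_2\ge\Phi(\lambda q_1)\ge\lambda\Phi q_1+(1-\lambda)\Phi0\ge\Big(\lambda+\frac{1-\lambda}{C'}\Big)q_1.$$
This forces $\lambda=1$.

**Step 4: Conclusion.** By (3.2) and Itô's formula, $(1-p^*(Y^1_\sigma))\exp[-\int_0^\sigma p^*(Y^1)]$ is a bounded martingale up to time $\omega$. Hence $\Phi p^*=p^*$, and Steps 2–3 give $q^+\le p^*\le q^-$.

By (7.3), every limit process satisfies $\mathrm d\langle Y\rangle=w^*(Y)\,\mathrm d\tau$. The bound (6.4) follows from (7.1) for the catalyst, and from Proposition 7.1(a) with $F=p^*(z_1)h(z_2)$ for the reactant. Uniqueness for the martingale problem follows from the Yamada-Watanabe theorem, applied first to $Y^1$ and then to $Y^2$. Lemma 6.2 completes the proof. ∎
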